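\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\re}{{\rm Re\,}}
\newcommand{\im}{{\rm Im\,}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\db}{\bar\partial}
\newcommand{\lo}{{\rm low}}
\newcommand{\hi}{{\rm high}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Typical orbits in the sine family]{Almost every unbounded orbit in the sine family is fast escaping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
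Let $f_\lambda(z)=\lambda\sin z$ and let $A(f_\lambda)$ be its fast escaping set. We prove that, for almost every complex $\lambda$, the critical values of $f_\lambda$ either have bounded orbits or belong to $A(f_\lambda)$. We also prove that, for every $\lambda$ off the unit circle, almost every point of the plane has a bounded orbit or belongs to $A(f_\lambda)$. No assumption is made about recurrence, or about derivatives along the critical orbit. Thus oscillation and slow escape are negligible for area in both planes, although oscillation is the generic behaviour in the bifurcation locus. The proofs rest on a continuum through the origin that cuts the plane in two and whose orbit has bounded real parts, and on a transversality theorem that needs no summability condition.
\end{abstract}

\maketitle

\section{Introduction}

For a transcendental entire function $f$, we write $f^n$ for its iterates, $J(f)$ for its Julia set, $I(f)$ for the set of points whose orbits tend to infinity, and $K(f)$ for the set of points whose orbits are bounded; see \cite{Be,BR} for background. The {\it fast escaping set}, which goes back to Bergweiler and Hinkkanen \cite{BH}, is
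\[
A(f)=\{z:\text{for some } L\ge0,\ |f^{n+L}(z)|\ge M^n(R)\text{ for all } n\ge 0\}.
\]
Here $M(r)=\max_{|z|=r}|f(z)|$, and $R$ is so large that $M(r)>r$ for $r\ge R$. Rippon and Stallard \cite{RS} showed that $A(f)$ carries much of the topological structure of $I(f)$. The question behind this paper is whether it also accounts for the {\it typical} unbounded orbit.

We consider the sine family
\[
f_\lambda(z)=\lambda\sin z,\quad \lambda\in\C\setminus\{0\},
\]
whose study was begun by Fatou \cite{Fa}. The critical values are $\pm\lambda$. Since $f_\lambda$ is odd, the two critical orbits behave alike, and we call
\[
v_n=v_n(\lambda)=f_\lambda^n(\lambda),\quad n\ge0,
\]
{\it the critical orbit}.

McMullen \cite{Mc} proved that $I(f_\lambda)$ has positive area, and the points that he constructed lie in $A(f_\lambda)$. To say what happens to the rest of the plane, one has needed information about the critical orbit. By a theorem of Bock \cite{Bo}, almost every orbit in $J(f_\lambda)$ approaches the closure of the critical orbits in the sphere, but this says little when that closure is large. Schleicher \cite{Sc} showed that almost every point escapes if the critical points are strictly preperiodic, and Rempe and van Strien \cite{RvS} studied functions whose singular orbits are bounded and non-recurrent.

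In the parameter plane, one would like an analogue of Lyubich's theorem \cite{Ly} that almost every real quadratic map is regular or stochastic. For complex quadratic polynomials, Lyubich and Shishikura showed that the finitely renormalisable parameters on the boundary of the Mandelbrot set have zero area; see \cite{ALS}. A transcendental family presents a possibility that has no polynomial counterpart. The critical orbit may be unbounded and yet return to a bounded set infinitely often, or it may escape slowly. Our main result is that all of this is negligible.

\begin{theorem}\label{main1}
For almost every $\lambda\in\C$, either the critical orbit of $f_\lambda$ is bounded or $\lambda\in A(f_\lambda)$.
\end{theorem}

The corresponding result in the dynamical plane holds for every parameter off the unit circle.

\begin{theorem}\label{main2}
Let $\lambda\ne0$ and $|\lambda|\ne1$.
\begin{itemize}
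\item[(a)] Almost every point of $\C$ belongs to $K(f_\lambda)\cup A(f_\lambda)$.
\item[(b)] If the critical orbit is unbounded, then $J(f_\lambda)=\C$ and almost every point of $\C$ belongs to $A(f_\lambda)$.
\end{itemize}
\end{theorem}

Note that part (b) applies even when the critical orbit is dense in the plane.

We introduce the sets of parameters
\[
\mathcal A=\{\lambda:\lambda\in A(f_\lambda)\},\qquad
\mathcal E=\{\lambda\notin\mathcal A:(v_n(\lambda))\text{ is unbounded}\}.
\]
Theorem~\ref{main1} states that $\mathcal E$ has zero area. We deduce it from the following result, in which $D(a,r)$ is the open disc with centre $a$ and radius $r$.

\begin{theorem}\label{main3}
If $\lambda_0\in\mathcal E$ and $|\lambda_0|>1$, then
\[
\limsup_{r\to0}\frac{\area(\mathcal A\cap D(\lambda_0,r))}{r^2}>0.
\]
\end{theorem}

Area and Baire category give opposite answers here. The {\it bifurcation locus} is the set of $\lambda\neq 0$ near which the functions $v_n$ do not form a normal family.

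\begin{corollary}\label{main4}
The null set $\mathcal E$ contains a residual subset of the bifurcation locus. Every neighbourhood of every point of the bifurcation locus meets $\mathcal A$ in a set of positive area.
\end{corollary}

The main obstacle in the proofs is that the critical orbit may move outwards very slowly, each new point lying close to an earlier one. There is then no evident disc that can be pulled back along it. For polynomials, one uses external rays that land together to cut up the plane. The landing theorem of Benini and Rempe \cite{BRe} supplies such rays for entire functions, but only when the singular orbits are bounded; see also the work of Qiu and Wang \cite{QW} on cosine maps with a fixed critical point. In Section 3 we prove the following substitute. For $B>0$, let
\[
Y_B=\{z:|\re f_\lambda^n(z)|\le B\text{ for all }n\ge0\}.
\]

\begin{theorem}\label{main5}
Let $\lambda\in\mathcal E$ and $|\lambda|>1$.
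\begin{itemize}
\item[(a)] For some $X>0$, there is an unbounded closed connected set $\Gamma\subset Y_X$ with $0\in\Gamma=-\Gamma$.
\item[(b)] We have $J(f_\lambda)=\C$ and, for each $B>0$, there exist $c>0$ and $\theta>1$ such that $|(f_\lambda^n)'(z)|\ge c\theta^n$ for all $z\in Y_B$ and $n\ge0$.
\end{itemize}
\end{theorem}

Section 2 contains the basic estimates. In Section 4 we use translates of $\Gamma$ to prove Theorem~\ref{main2}. In Section 5 we show that the first point of the critical orbit to lie beyond a distant translate of $\Gamma$ moves rapidly with the parameter. Transversality results of this kind are usually obtained from the convergence of $\sum|(f^n)'(v_0)|^{-1}$, as in the work of Levin \cite{Le}. That condition is not available here. Instead we combine Theorem~\ref{main2} with Rempe's theorem on line fields \cite{Re}. Theorem~\ref{main3} and its consequences are proved in Section 6.

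{\it Remark.} We do not determine the typical behaviour of {\it bounded} critical orbits. The sine family contains copies of the Mandelbrot set, so that problem is bound up with the conjecture that the boundary of the Mandelbrot set has zero area; see \cite{Li}. Nor does our method cover the circle $|\lambda|=1$ in Theorem~\ref{main2}.

\section{Basic properties of sine maps}

In this section and the next two, $\lambda$ is fixed and $f=f_\lambda$. Constants $C$ depend on $\lambda$ and may change from line to line. The {\it height} of $z$ is $|\im z|$. We have $f(-z)=f(z+\pi)=-f(z)$ and
\begin{equation}\label{size}
|\lambda|\sinh|\im z|\le |f(z)|,\ |f'(z)|\le|\lambda|\cosh|\im z|.
\end{equation}
We use the following standard facts; see \cite{Be,EL}.

\begin{itemize}
\item[(F1)] The singular values of $f^n$ are $\pm v_0,\dots,\pm v_{n-1}$. If a simply connected domain contains at most one of $\pm\lambda$, then each component of its preimage is simply connected and is mapped properly, with degree at most $2$.
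\item[(F2)] There are no wandering domains or Baker domains, so the Fatou set lies in $K(f)$. An attracting or parabolic cycle attracts a critical value, and the boundary of a Siegel disc lies in the closure of $\{\pm v_n: n\ge0\}$.
\item[(F3)] If a domain $U$ meets $J(f)$, then $f^n(U)$ contains any given compact set for all large $n$. Hence, if branches of $f^{-n_k}$ on $U$, with $n_k\to\infty$, converge locally uniformly to a finite limit, then the limit is constant.
\end{itemize}

We begin with a test for fast escape.

\begin{lemma}\label{fast}
Suppose that $y_n\to\infty$, and that $y_{n+1}\ge e^{y_n/2}$ and $|f^n(z)|\ge y_n-1$ for all large $n$. Then $z\in A(f)$.
\end{lemma}
\begin{proof}
Put $t_n=y_n/4$. For large $n$ we have $M(t_n)\le|\lambda|e^{t_n}\le e^{2t_n}/4\le t_{n+1}$ and $|f^n(z)|\ge t_n$. So $|f^{n+L}(z)|\ge M^n(t_L)$ for all $n\ge0$, if $L$ is large.
\end{proof}

For large $T$, let
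\[
G_T=\{z:|\im z|\ge T\text{ and }|\im f^{n+1}(z)|\ge e^{|\im f^n(z)|/2}\text{ for all }n\ge0\}.
\]
This set is forward invariant, lies in $A(f)$, and satisfies $|f'|\ge2$ on $G_T$. We call a point {\it good} if its orbit enters such a set. By \eqref{size}, for each $B$ there is $T$ such that
\begin{equation}\label{high}
Y_B\cap\{|\im z|\ge T\}\subset G_T.
\end{equation}
In particular, {\it an unbounded orbit that is not fast escaping has unbounded real parts.}

The next lemma and its proof are due to McMullen \cite{Mc}.

\begin{lemma}\label{mcm}
Fix a grid of squares of side $\sigma\le1$. If $T$ is large enough, then $G_T$ contains at least half of the area of every grid square in $\{|\im z|\ge T\}$.
\end{lemma}
\begin{proof}
Let $Q$ be such a square and let $y$ be the least height on $Q$. Then $f$ is univalent on $Q$. The image $f(Q)$ has area comparable to $e^{2y}$, and its perimeter and diameter are $O(e^y)$. So the grid squares in $f(Q)\cap\{|\im w|\ge e^{(y+1)/2}\}$ cover all but a proportion $O(e^{-y/2})$ of $f(Q)$. We repeat this in each of these squares.

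The inverse branches involved contract strongly, so their compositions extend univalently to discs of radius $2$ concentric with the squares. By Koebe's theorem they have uniformly bounded distortion on the squares. The points of $Q$ that survive every stage lie in $G_T$ and make up a proportion at least $\prod_n(1-Ce^{-y_n/2})$, where $y_0=T$ and $y_{n+1}=e^{y_n/2}$. The product tends to $1$ as $T\to\infty$.
\end{proof}

\begin{definition}
A set $E$, not necessarily bounded, is {\it expanding} if $f(E)\subset E$ and there exist $c>0$ and $\theta>1$ such that $|(f^n)'(z)|\ge c\theta^n$ for $z\in E$ and $n\ge0$.
\end{definition}

Finite unions of expanding sets are expanding. If $E$ is expanding, then so is $(E\cup-E)+\pi\Z$. Also, $|\cos z|$ is bounded below on $E$, so
\begin{equation}\label{ratio}
|\sin\zeta|+|\cos\zeta|\le C|\cos z|,\quad\text{for }z\in E,\ |\zeta-z|\le1.
\end{equation}

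\begin{lemma}\label{dense}
Suppose that $J(f)=\C$.
\begin{itemize}
\item[(a)] For each $s>0$, there exist $\kappa>0$ and an expanding set of good points that occupies a proportion at least $\kappa$ of every disc of radius at least $s$.
\item[(b)] Let $\Lambda$ be a closed expanding set. There exist $\kappa>0$ and an expanding set $E'$ of good points such that $E'\cap D(a,d/8)$ contains a set of area $\kappa d^2$ whenever $d=1$, or $0<d<1$ and $\dist(a,\Lambda)\le d$.
\end{itemize}
\end{lemma}
\begin{proof}
{\it (a)} Take a $\pi$-periodic grid of side less than $\min\{1,s/10\}$, and take $T$ as in Lemma~\ref{mcm}. Up to translation by $\pi\Z$, only finitely many grid squares $Q$ are not contained in $\{|\im z|\ge T\}$. By (F3), each such $Q$ contains a compact set of positive area that is mapped into $G_T$ by some $f^k$ and contains no critical point of $f^k$. Add to $G_T$ the forward orbits of these compact sets, and the negatives and $\pi\Z$-translates of these orbits. The result is expanding and occupies a definite proportion of every grid square.

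{\it (b)} Let $\delta>0$ be small and let $E_1$ be given by part (a) with $s=\delta/16$. This deals with $d\ge\delta$. Now suppose that $d<\delta$, $x\in\Lambda$ and $|a-x|\le d$. Let $j$ be least such that $d|(f^j)'(x)|\ge\delta$. Since $\Lambda$ is expanding,
\[
d|(f^i)'(x)|\le C\delta\theta^{-(j-1-i)},\quad\text{for }0\le i<j.
\]
By \eqref{ratio}, $f''/f'$ is bounded on a uniform neighbourhood of $\Lambda$. So, if $\delta$ is small enough, induction on $i$ shows that, for $z\in D(x,2d)$,
\[
|f^i(z)-f^i(x)|\le4d|(f^i)'(x)|\ \ (i<j),\qquad
\left|\frac{(f^l)'(f^i(z))}{(f^l)'(f^i(x))}-1\right|\le\frac12\ \ (i+l\le j).
\]
Thus $f^j$ is univalent with bounded distortion on $D(x,2d)$, and $f^j(D(a,d/8))$ contains a disc of radius $d|(f^j)'(x)|/16\ge s$. Hence $D(a,d/8)\cap f^{-j}(E_1)$ has area at least $\kappa d^2$, with $\kappa$ independent of $a$ and $d$.

Let $E'$ consist of $E_1$ and the forward orbits of all these sets. The second estimate above shows that $E'$ is expanding.
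\end{proof}

Expanding sets move holomorphically, by the usual shadowing argument.

\begin{lemma}\label{motion}
Let $E=-E$ be an expanding set for $f=f_{\lambda_0}$ that contains $0$ and $\pi$. There is a holomorphic motion $h_\lambda$ of $\C$ over a disc $D(\lambda_0,2\rho)$, with $h_{\lambda_0}$ the identity, such that $h_\lambda$ is odd, fixes $0$ and $\pi$, and satisfies
\[
h_\lambda(f(z))=f_\lambda(h_\lambda(z)),\quad |h_\lambda(z)-z|\le1,\quad f_\lambda'(h_\lambda(z))\neq0,\quad\text{for }z\in E.
\]
\end{lemma}
\begin{proof}
For $z\in E$, put $z_n=f^n(z)$ and write
\[
f_\lambda(z_n+u)=z_{n+1}+f'(z_n)(u+R_n(\lambda,u)).
\]
By \eqref{ratio}, for $|u|\le 1$ we have $|R_n|\le C(|\lambda-\lambda_0|+|u|^2)$ and $|\partial_uR_n|\le C(|\lambda-\lambda_0|+|u|)$. If $(u_n)$ is a sequence with $|u_n|\le 1$, then $(z_n+u_n)$ is an orbit of $f_\lambda$ if and only if
\[
u_n=-\sum_{j\ge0}\frac{R_{n+j}(\lambda,u_{n+j})}{(f^j)'(z_n)},\quad\text{for }n\ge0.
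\]
Take $\eta$ small and then $\rho$ small, independently of $z$. The right side is a contraction of the ball of radius $\eta$ in $\ell^\infty$. Its fixed point is holomorphic in $\lambda$ and has norm at most $\eta/2$. Put $h_\lambda(z)=z+u_0$.

The stated properties on $E$ follow from the uniqueness of the fixed point and the smallness of $\eta$. If $h_\lambda(z)=h_\lambda(z')$, then the $f$-orbits of $z$ and $z'$ stay within $\eta$ of each other, so $z=z'$ by uniqueness for $\lambda=\lambda_0$. Finally, we extend the motion $z^2\mapsto h_\lambda(z)^2$ to $\C$ by S{\l}odkowski's theorem \cite{Sl}, and take square roots.
\end{proof}

\section{Continua with bounded real parts}

In this section we prove Theorem~\ref{main5}, so $\lambda\in\mathcal E$ and $|\lambda|>1$. In particular, $\re v_n$ is unbounded. The function
\[
u_n(z)=\max_{0\le j\le n}|\re f^j(z)|
\]
is even and subharmonic. The {\it width} of a set is the supremum of $|\re(z-z')|$ over its points $z,z'$. We often use the following observation. If $\Gamma=-\Gamma$ is unbounded, connected and contained in $\{|\re z|\le X\}$, then it meets every path from $\{\re z<-X\}$ to $\{\re z>X\}$.

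\begin{lemma}\label{width}
Let $Z=\{z:u_n(z)<B\}$ and suppose that $\lambda\notin Z$. If $f^{-1}(Z)$ contains an unbounded connected set $\Gamma$ with $0\in\Gamma\subset\{|\re z|\le X\}$, then every connected subset of $f^{-1}(Z)$ has width at most $2X+2\pi$.
\end{lemma}
\begin{proof}
The open set $f^{-1}(Z)$ is invariant under $z\mapsto-z$ and $z\mapsto z+\pi$, so we can assume that $\Gamma=-\Gamma$. A path in $f^{-1}(Z)$ of width greater than $2X+2\pi$ would meet both $\Gamma+m\pi$ and $\Gamma+(m+1)\pi$, for some $m\in\Z$. There would then be a path $\alpha$ in $f^{-1}(Z)$ from $0$ to $\pi$.

Now $f\circ\alpha$ is a closed curve in $Z$. We have $\lambda^2-f(z)^2=\lambda^2\cos^2z$, and $\cos z$ goes from $1$ to $-1$ along $\alpha$. So the sum of the winding numbers of $f\circ\alpha$ about $\lambda$ and $-\lambda$ is odd. The maximum principle gives $u_n(\lambda)=u_n(-\lambda)<B$, which is a contradiction.
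\end{proof}

Next we estimate inverse branches above the level reached by the critical orbit. Put
\[
H_n=\max_{0\le j\le n}|\im v_j|.
\]
By \eqref{size}, $H_n\to\infty$. Let $H\ge H_n$ be large. By a {\it half-strip} we mean a set
\[
S=\{w:|\re w-x|\le2,\ \pm\im w\ge H+1\},
\]
where $x$ is real. We write $S_\lo$ and $S_\hi$ for the parts of $S$ at heights at most $e^{2H}$ and at least $e^{2H}$, respectively. For $m\le n+1$, every branch of $f^{-m}$ at a point of $S$ extends univalently to the half-plane $\{\pm\im w>H\}$, by (F1). We call this extension a {\it branch of order $m$ over $S$}.

\begin{lemma}\label{strips}
There is an absolute constant $C_0$ such that, if $H\ge H_n$ is large enough and $\Psi$ is a branch of order $m$ over $S$, where $1\le m\le n+1$, then the following hold.
\begin{itemize}
\item[(a)] We have $|\Psi'(w)|\le4\pi/(|\im w|-H)$, and $\diam\Psi(S_\lo)\le C_0H$.
\item[(b)] Put $\psi=f^{m-1}\circ\Psi$. There exist a half-strip $\widehat S\supset\psi(S_\hi)$ and a branch $\widehat\Psi$ of order $m-1$ over $\widehat S$ such that $\Psi=\widehat\Psi\circ\psi$ on $S_\hi$.
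\item[(c)] The width of $\Psi(S)$ is at most $C_0(m+1)H$.
\end{itemize}
\end{lemma}
\begin{proof}
{\it (a)} The function $f$ is injective on the image of $\Psi$, so this image contains no disc of radius greater than $\pi$. Koebe's one-quarter theorem gives the first estimate, and the second follows by integration.

{\it (b)} By \eqref{size}, the points of $\psi(S_\hi)$ have height at least $2H-\log|\lambda|\ge H+1$. At large heights, $\arg f(z)$ differs from $\mp\re z$ by a constant and a small error. Since $\arg w$ varies by less than $\pi$ on $S$, the connected set $\psi(S_\hi)$ has width less than $4$, and so it lies in a half-strip $\widehat S$. Choose $\widehat\Psi$ so that $\widehat\Psi\circ\psi=\Psi$ at one point of $S_\hi$. The identity then holds throughout $S_\hi$.

{\it (c)} This follows from parts (a) and (b) by induction on $m$, since $S$ has width $4$.
\end{proof}

Let $\varphi$ be the branch of $f^{-1}$ that fixes $0$. Since $|\lambda|>1$, we can choose $r\in(0,1)$ and $\eps>0$ such that, with $D_r=D(0,r)$, the branch $\varphi$ is defined on $D_r\cup f(D_r)$, we have $\varphi\circ f(z)=z$ on $D_r$, and
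\begin{equation}\label{phi}
\varphi(D_r)\subset D(0,r-\eps).
\end{equation}

The proof of Theorem~\ref{main5} part (a) divides into two cases, according to the speed at which the critical orbit moves outwards. In the second case we push short pieces of curves into $D_r$. This idea comes from the landing theorems of Benini and Lyubich \cite{BL} and Benini and Rempe \cite{BRe}. Here the pieces are shown to be short by counting areas.

\begin{proof}[Proof of Theorem~\ref{main5} part (a)]
It is enough to find $X$ such that,
\begin{equation}\label{goal}
\text{for each $m$, the component $\Gamma_m$ of $\{u_m\le X\}$ containing $0$ is unbounded.}
\end{equation}
Indeed, the sets $\Gamma_m\cup\{\infty\}$ are then nested continua, so their intersection is a continuum. After removing $\infty$, the component containing $0$ is closed, symmetric and unbounded, exactly as in the first proof of \cite[Theorem 1.1]{RS}.

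\smallskip
{\bf Case 1.} {\it We have $|\re v_n|>n^2H_n$ for infinitely many $n$.}

Take a large such $n$ and put $H=H_n$. Choose a ray from $0$, with argument in $[\pi/4,3\pi/4]$, that makes an angle of at least $1/(10n)$ with the direction of each of $\pm v_0,\dots,\pm v_n$. Let $\gamma_0$ be the curve that follows this ray up to height $H+1$ and then goes vertically to $\infty$. For $i\le n+1$, let $\gamma_i$ be the lift of $\gamma_0$ under $f^i$ that starts at $0$.

The part of $\gamma_0$ in $D_r$ lifts into $D_r$. At any other point $w$ of the first segment, the disc $D(w,|w|/(20n))$ contains no singular value of $f^i$. As in Lemma~\ref{strips} part (a), the inverse branch therefore has derivative at most $Cn/|w|$ in modulus. So this part of $\gamma_0$ lifts to a curve of length at most $CnH$. Applying Lemma~\ref{strips} part (c) to the vertical part, we obtain
\[
\gamma_i\subset\{|\re z|\le X_0\},\quad\text{for }0\le i\le n+1,\quad\text{where }X_0=CnH.
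\]

Put $X=|\re v_n|$ and $Z=\{u_n<X\}$. Then $\pm\lambda\notin Z$, and $2X_0+2\pi<X$ since $n$ is large. Also $\gamma_n\subset Z$ and $\gamma_{n+1}\subset f^{-1}(Z)$. By Lemma~\ref{width}, every curve in $Z$ that starts at $0$ has a lift that starts at $0$ and lies in $\{|\re z|<X\}$. This lift again lies in $Z$. So we can continue to lift indefinitely, obtaining unbounded curves $\gamma_m\subset\{u_m\le X\}$ that start at $0$. This proves \eqref{goal}.

\smallskip
{\bf Case 2.} {\it We have $|\re v_n|\le n^2H_n$ for all large $n$.}

We first show that $H_n\le10\log n$ for infinitely many $n$. For large $n$, choose $j\le n$ such that $|\im v_j|=H_n$. Then
\[
\sinh H_n\le|v_{j+1}|\le((n+1)^2+1)H_{n+1}.
\]
If $H_n>10\log n$ for all large $n$, then this gives $H_{n+1}\ge e^{H_n/2}>H_n$, and hence $H_{n+1}=|\im v_{n+1}|$, for all large $n$. By Lemma~\ref{fast} we would have $\lambda\in A(f)$, contrary to hypothesis.

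Now fix a large $n$ such that $H_n\le H:=10\log n$. Let $e(z)$ be the least $j\ge0$, if any, for which $|\im f^j(z)|>H$, and put
\[
A_k=\{z\in D(0,H^2):e(z)\in\{k,k+1\}\}.
\]
Each point lies in at most two of these sets. So we can fix $k\in[n/2,n]$ such that
\begin{equation}\label{smallarea}
\area A_k\le CH^4/n.
\end{equation}

We call a triple $(S,\Psi,b)$ {\it admissible} if $S$ is a half-strip, $b\in S_\lo$, $\Psi$ is a branch of order $k$ over $S$, and
\[
\Psi(b)\in D_r,\qquad|\re f^i(\Psi(b))|\le C_0(i+1)H,\quad\text{for }0\le i\le k.
\]
Admissible triples exist. To see this, start from the point $b$ at height $H+1$ on the positive imaginary axis, and repeatedly take preimages in $\{|\re z|\le\pi/2\}$. By \eqref{size}, after at most $H$ steps we reach a compact set that depends only on $\lambda$. By (F3), a bounded number of further steps, within a bounded set, brings us into $D_r$. We then apply $\varphi$ until $k$ steps have been taken.

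Given an admissible triple, let $\Psi_1$ be the branch of order $k+1$ over $S$ with $\Psi_1(b)=\varphi(\Psi(b))$. Then $f\circ\Psi_1=\Psi$. We claim that
\begin{equation}\label{inside}
\Psi_1(S_\lo)\subset D_r,\quad\text{and hence}\quad\Psi_1=\varphi\circ\Psi\ \text{ on }S_\lo.
\end{equation}
Let $\Omega$ be the union of the discs $D(w,(|\im w|-H)/2)$, for $w\in S_\lo$. By Lemma~\ref{strips} part (a), each of the sets $f^i(\Psi_1(\Omega))$, $0\le i\le k$, has diameter at most $CH$. So these sets lie in $\{|\re z|\le n^2\}$, and $\Psi_1(\Omega)\subset D(0,H^2)$.

Let $z\in\Psi_1(\Omega)$ and put $z_i=f^i(z)$. Then $z_{k+1}\in\Omega$, so $|\im z_{k+1}|>H$ and $|z_{k+1}|\le3e^{2H}$. By \eqref{size}, $|\im z_k|\le2H+2$, so $|z_k|\le2n^2$. Next, $|\im z_{k-1}|\le\log(4n^2+1)\le H$, so $|z_{k-1}|\le2n^2$, and so on. Thus $\Psi_1(\Omega)\subset A_k$.

The mean value inequality for $|\Psi_1'|^2$ and \eqref{smallarea} now give
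\[
|\Psi_1'(w)|\le\frac{CH^2}{\sqrt n\,(|\im w|-H)},\quad\text{for }w\in S_\lo.
\]
Hence $\diam\Psi_1(S_\lo)\le CH^3/\sqrt n<\eps$, since $n$ is large. Together with \eqref{phi}, this proves \eqref{inside}.

Apply Lemma~\ref{strips} part (b) to $\Psi_1$, obtaining $\psi$, $\widehat S$ and a branch $\widehat\Psi$ of order $k$, with $\Psi_1=\widehat\Psi\circ\psi$ on $S_\hi$. The segment $S_\lo\cap S_\hi$ is mapped by $\psi$ to heights at most $2H+2$, and so into $\widehat S_\lo$. Take a point $w_1$ of this segment and put $\widehat b=\psi(w_1)$. Then $\widehat\Psi(\widehat b)=\Psi_1(w_1)\in D_r$. For $1\le i\le k$, the point $f^i(\widehat\Psi(\widehat b))=f^{i-1}(\Psi(w_1))$ is within $C_0H$ of $f^{i-1}(\Psi(b))$. So $(\widehat S,\widehat\Psi,\widehat b)$ is admissible.

Put $X=1+C_0(k+1)H$. We show by induction on $m$ that, for every admissible triple, there is a continuous map $\Theta:S\to\C$ such that
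\[
f^m\circ\Theta=\Psi,\qquad\Theta=\varphi^m\circ\Psi\ \text{ on }S_\lo,\qquad\Theta(S)\subset\{u_m\le X\}.
\]
For $m=0$ we take $\Theta=\Psi$ and use Lemma~\ref{strips} part (c). For $m\ge1$, let $\widehat\Theta$ be the map corresponding to $m-1$ and $(\widehat S,\widehat\Psi,\widehat b)$, and define
\[
\Theta=\varphi^{m-1}\circ\Psi_1\ \text{ on }S_\lo,\qquad\Theta=\widehat\Theta\circ\psi\ \text{ on }S_\hi.
\]
On $S_\lo\cap S_\hi$ we have $\widehat\Theta\circ\psi=\varphi^{m-1}\circ\widehat\Psi\circ\psi=\varphi^{m-1}\circ\Psi_1$, so the definitions agree. The three properties follow from \eqref{inside}, the induction hypothesis and the case $m=0$.

The set $\Theta(S)\cup\varphi^m(D_r)$ is connected, contains $0$ and lies in $\{u_m\le X\}$. It is unbounded because $f^{m+k}\circ\Theta$ is the identity on $S$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main5} part (b)]
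Let $X$ be as in part (a). We can assume that $B\ge X$. Put $B'=B+2X+2\pi+1$, choose $n$ such that $|\re v_n|\ge B'$, and let $Z=\{u_n<B'\}$. Then $\pm\lambda\notin Z$ and $\Gamma\subset Y_B\subset Z\cap f^{-1}(Z)$, so Lemma~\ref{width} applies.

Let $y\in Y_B$ and let $U\subset Z$ be a simply connected domain containing $f(y)$. The branch of $f^{-1}$ taking $f(y)$ to $y$ is univalent on $U$. By Lemma~\ref{width} its image lies in $\{|\re z|<B'\}$, and hence in $Z$. Repeating this, we find that
\begin{equation}\label{pull}
\parbox{0.8\textwidth}{every disc in $Z$ can be pulled back univalently along every backward orbit in $Y_B$, and these branches form a normal family.}
\end{equation}

By (F2), to prove that $J(f)=\C$ we need only exclude a cycle of Siegel discs. Every path in such a disc has a bounded orbit, so it lies in some $Y_B$ and has width at most $2X+2\pi$. Hence the closure of the whole cycle lies in some $Y_B$. Take a disc $U\subset Z$ centred at a boundary point of one of the Siegel discs, and a point $y\in U$ of that Siegel disc. Pull $U$ back along the backward orbit of $y$ in the cycle. The values of these branches at $y$ are bounded, and their derivatives at $y$ are bounded away from $0$. This contradicts \eqref{pull} and (F3).

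Finally, take $T$ as in \eqref{high} and let $Y^0=Y_B\cap\{|\im z|\le T\}$. This set is compact and contains no critical point. By \eqref{pull}, (F3) and compactness, there exists $N$ such that $|(f^m)'(z)|\ge2$ whenever $m\ge N$ and $z,f(z),\dots,f^m(z)\in Y^0$. An orbit in $Y_B$ that leaves $Y^0$ stays in $G_T$, where $|f'|\ge2$. So $Y_B$ is expanding.
\end{proof}

We record the consequence of Theorem~\ref{main5} that is used below. Let
\[
\Lambda=Y_X+\pi\Z.
\]
This is a closed expanding set, and $f(\Lambda)\subset Y_X$. For integers $k$ with $k\pi>2X+10$, let $F_k^+$ be the component of $\C\setminus(\Gamma+k\pi)$ that contains $\{\re z>k\pi+X\}$, and put $F_k=F_k^+\cup(-F_k^+)$. Then
\begin{equation}\label{Fk}
\{|\re z|>k\pi+X\}\subset F_k\subset\{|\re z|>k\pi-X\},\qquad\partial F_k\subset\Lambda,
\end{equation}
and
\begin{equation}\label{nice}
f^j(\partial F_k)\subset Y_X\subset\C\setminus\overline{F_k},\quad\text{for }j\ge1.
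\end{equation}

\section{The area of $A(f)$}

In this section we prove Theorem~\ref{main2}. We use a standard method of passing from large scales to small ones.

\begin{lemma}\label{density}
Let $N$ be a completely invariant measurable set, let $z\in J(f)$ and let $q,\kappa>0$. Suppose that, for infinitely many $n$, there exist $d\in(0,1]$ and a simply connected domain $U\ni z$ such that $f^n:U\to D(f^n(z),d)$ is proper of degree at most $q$, and
\[
\area(D(f^n(z),d/2)\setminus N)\ge\kappa d^2.
\]
Then $z$ is not a Lebesgue density point of $N$.
\end{lemma}
\begin{proof}
Let $\chi:\D\to U$ be conformal with $\chi(0)=z$. Then $\beta=(f^n\circ\chi-f^n(z))/d$ is a Blaschke product of degree at most $q$ that fixes $0$. The component of $\beta^{-1}(D(0,1/2))$ containing $0$ is mapped onto $D(0,1/2)$. It lies in $D(0,r_0)$, where $r_0<1$ depends only on $q$; see \cite{ST}. Since $|\beta'|\le(1-r_0^2)^{-1}$ there, the set $D(0,r_0)\setminus\chi^{-1}(N)$ has area at least $\kappa(1-r_0^2)^2$.

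By Koebe's theorem, the complement of $N$ occupies a definite proportion of a disc about $z$ of radius comparable to $|\chi'(0)|$. Also $\chi'(0)\to0$ as $n\to\infty$, by (F3), because $f^n(U)$ has diameter at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
There are three cases.

\smallskip
{\it The critical orbit is bounded.} Let $N=\C\setminus(K(f)\cup A(f))$. By (F2), $N\subset J(f)$. Every square either meets the Fatou set or, by (F3) and Lemma~\ref{mcm}, meets $A(f)$ in positive area. By periodicity and Lemma~\ref{mcm}, the complement of $N$ has area bounded below in all discs of radius $1/2$. If $z\in N$, then infinitely many of the discs $D(f^n(z),1)$ miss the critical orbits, and so pull back univalently to $z$. By Lemma~\ref{density}, $N$ has no density point, and so it has zero area.

\smallskip
{\it We have $\lambda\in A(f)$.} Then $J(f)=\C$, by (F2). For some $L$ and all $j\ge L$ we have $M^{j-L}(R)\le|v_j|\le M^{j+L}(R)$. So there exists $q_0$ such that every disc of radius at most $1$ contains $\pm v_j$ for at most $q_0$ values of $j$. Fix a positive $d<\min\{1,\inf_j|v_j|\}$. No disc of radius $d$ contains both $v_j$ and $-v_j$. By (F1), all pullbacks of such discs are simply connected and have degree at most $2^{q_0}$. Lemma~\ref{dense} part (a) and Lemma~\ref{density} show that $\C\setminus A(f)$ has no density point.

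\smallskip
{\it We have $\lambda\in\mathcal E$.} If $|\lambda|<1$, then $0$ is attracting and the critical orbit is bounded. So $|\lambda|>1$, and Theorem~\ref{main5} applies. In particular, $J(f)=\C$. By Lemma~\ref{dense} part (b), applied to $Y_B$, no point of $Y_B$ is a density point of $K(f)$. Since $K(f)\subset\bigcup_BY_B$, it has zero area.

Now let $z\in N=\C\setminus(K(f)\cup A(f))$. Its orbit has unbounded real parts. For large $k$, let $a=f^n(z)$ be the first point of this orbit in $F_k$, and put
\[
d=\min\{1,\dist(a,\partial F_k)\},\qquad D=D(a,d)\subset F_k.
\]
Let $U_j$ be the component of $f^{-j}(D)$ that contains $f^{n-j}(z)$. For $1\le j\le n$, the set $U_j$ misses $\partial F_k$, by \eqref{nice}, and contains a point outside $F_k$. So $U_j\cap F_k=\emptyset$. Therefore the points of $U_j$ enter $F_k$ for the first time after exactly $j$ steps.

The two critical values enter $F_k$ at the same time, at opposite points, and $D$ contains at most one of these points. So at most one of the sets $U_j$ contains a critical value, and it contains only one. By (F1), $U_n$ is simply connected and $f^n:U_n\to D$ is proper of degree at most $2$. By \eqref{Fk} and Lemma~\ref{dense} part (b), $D(a,d/2)\setminus N$ has area at least $\kappa d^2$, with $\kappa$ independent of $k$. As $n\to\infty$ when $k\to\infty$, Lemma~\ref{density} shows that $N$ has zero area.
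\end{proof}

\section{Transversality}

In the last two sections we fix $\lambda_0\in\mathcal E$ with $|\lambda_0|>1$. The sets $Y_X$, $\Lambda$ and $F_k$ refer to $f_{\lambda_0}$. Let $E'$ be the set given by Lemma~\ref{dense} part (b) for $\Lambda$, and let $h_\lambda$, for $\lambda\in D(\lambda_0,2\rho)$, be the motion given by Lemma~\ref{motion} for
\[
E=\Lambda\cup E'\cup(-E').
\]
We put $F_k(\lambda)=h_\lambda(F_k)$ and $Y(\lambda)=h_\lambda(Y_X)$. By \eqref{nice},
\begin{equation}\label{nice2}
f_\lambda(\partial F_k(\lambda)\cup Y(\lambda))\subset Y(\lambda)\subset\C\setminus\overline{F_k(\lambda)}.
\end{equation}
As $k\to\infty$, the sets $F_k(\lambda)$ leave every compact set, uniformly for $\lambda\in D(\lambda_0,\rho)$. We always take $k$ so large that they do not contain $0$, $\pi$ or $\pm\lambda$.

Let $\V$ be the space of continuous functions $V:\C\to\C$ such that $V(0)=V(\pi)=0$, $V(z)=O(|z|\log|z|)$ as $z\to\infty$, and the distributional derivative $\db V$ is in $L^\infty$. We use the following standard facts about such vector fields; see \cite[Chapter 3]{GL}. Each $V\in\V$ is determined by $\db V$, belongs to $W^{1,2}_{\rm loc}$, and has local modulus of continuity $O(t\log(1/t))$. The sets $\{V\in\V:\|\db V\|_\infty\le C\}$ are compact for locally uniform convergence.

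For $\lambda\in D(\lambda_0,\rho)$, define the velocity $W_\lambda$ of the motion by $W_\lambda(h_\lambda(z))=\partial_\lambda h_\lambda(z)$. The Beltrami coefficient of $h_{\lambda+t}\circ h_\lambda^{-1}$ is holomorphic for $|t|<\rho$ and vanishes at $t=0$. So the Ahlfors--Bers theorem and Schwarz's lemma give
\[
W_\lambda\in\V,\qquad\|\db W_\lambda\|_\infty\le1/\rho.
\]
The field $W_\lambda$ is odd. Differentiating the conjugacy in Lemma~\ref{motion}, we find that $V=W_\lambda$ satisfies
\begin{equation}\label{equi}
V(f_\lambda(z))=f_\lambda'(z)V(z)+\sin z
\end{equation}
for $z\in h_\lambda(E)$.

The next lemma is an infinitesimal pullback argument, in the tradition of Thurston and Sullivan; compare \cite{ALM}. Its point is that the bound does not depend on the length of the orbit.

\begin{lemma}\label{pullback}
Let $\lambda\in D(\lambda_0,\rho)$. Suppose that $v_n(\lambda)$ is the first point of the critical orbit in $F_k(\lambda)$ and that $D(v_n(\lambda),\delta)\subset F_k(\lambda)$. Put
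\[
\xi=v_n'(\lambda)-W_\lambda(v_n(\lambda)).
\]
Then there exists $V\in\V$ that satisfies \eqref{equi} for all $z\notin F_k(\lambda)$, and
\[
\|\db V\|_\infty\le1/\rho+|\xi|/\delta.
\]
\end{lemma}
\begin{proof}
Write $f$, $F$, $Y$, $W$ and $v_j$ for the objects at the parameter $\lambda$. Since $v_n$ is the first point of the orbit in $F$, the points $\pm v_0,\dots,\pm v_n$ are distinct and lie outside $Y\cup\{\pi\}$, and none of $v_0,\dots,v_{n-1}$ is a critical point. With $\tau(\zeta)=\max\{0,1-|\zeta|\}$, put
\[
\widetilde W(z)=W(z)+\xi\,\tau\Big(\frac{z-v_n}{\delta}\Big)-\xi\,\tau\Big(\frac{z+v_n}{\delta}\Big).
\]
Then $\widetilde W=W$ outside $F$, $\widetilde W(\pm v_n)=\pm v_n'$ and $\|\db\widetilde W\|_\infty\le1/\rho+|\xi|/\delta$.

Let $\V_0$ be the set of $V\in\V$ such that $V=W$ on $Y$ and $V(\pm v_j)=\pm v_j'$, for $0\le j\le n$. For $V\in\V_0$, define
\[
LV(z)=\frac{V(f(z))-\sin z}{f'(z)}.
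\]
Since $V(\pm\lambda)=\pm1$, the numerator is $O(|z-c|^2\log(1/|z-c|))$ near each critical point $c$. So $LV$ extends continuously to $\C$. It is $2\pi$-periodic, vanishes at $0$ and $\pi$, and is $O(1+|\im z|)$. Also $|\db LV|=|\db V|\circ f$ almost everywhere. Hence $LV\in\V$.

By \eqref{nice2} and \eqref{equi}, $LV=W$ on $\partial F\cup Y$. We can therefore define a continuous function by
\[
PV=\widetilde W\ \text{ on }F,\qquad PV=LV\ \text{ on }\C\setminus F.
\]
The function $\widetilde W-LV$ is continuous, lies in $W^{1,2}_{\rm loc}$ and vanishes on $\partial F$. So its product with the indicator function $1_F$ of the open set $F$ lies in $W^{1,2}_{\rm loc}$, and has gradient $1_F\nabla(\widetilde W-LV)$. Thus $PV\in\V$ and, almost everywhere,
\begin{equation}\label{dbar}
|\db PV|=|\db\widetilde W|\ \text{ on }F,\qquad|\db PV|=|\db V|\circ f\ \text{ on }\C\setminus F.
\end{equation}
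Since $v_{j+1}'=f'(v_j)v_j'+\sin v_j$, we have $PV(\pm v_j)=\pm v_j'$ for $j<n$. The same holds for $j=n$ by the choice of $\widetilde W$. So $P$ maps $\V_0$ into itself.

We obtain an element $V_0$ of $\V_0$ by modifying $\widetilde W$ in small discs about $\pm v_j$, $0\le j<n$. We take the discs so small that their points enter $F$ within $n$ steps. Put $V_m=P^mV_0$. By \eqref{dbar}, the norms $\|\db V_m\|_\infty$ are bounded.

Moreover, outside a null set, $|\db V_m(z)|$ can exceed $\|\db\widetilde W\|_\infty$ only if the orbit of $z$ avoids $F$ before time $m$ and $f^m(z)$ lies in one of the small discs. In that case, $z$ first enters $F$ at a time between $m$ and $m+n$. For a given $z$, this holds for only finitely many $m$. Hence
\begin{equation}\label{limsup}
\limsup_{m\to\infty}|\db V_m(z)|\le\|\db\widetilde W\|_\infty\quad\text{almost everywhere}.
\end{equation}

Let $V$ be a subsequential limit of the averages $(V_0+\dots+V_{m-1})/m$. By \eqref{limsup} and Fatou's lemma, $\|\db V\|_\infty\le\|\db\widetilde W\|_\infty$. For $z\notin F$ we have $V_m(f(z))=f'(z)V_{m+1}(z)+\sin z$, and averaging gives \eqref{equi}.
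\end{proof}

We also need a theorem of Rempe \cite{Re}: {\it a transcendental entire function with a bounded set of singular values has no invariant line field on its escaping set.}

\begin{theorem}\label{trans}
Let $k_i\to\infty$ and $\lambda_i\to\lambda_0$. Suppose that the hypotheses of Lemma~\ref{pullback} hold for each pair $k_i,\lambda_i$, with corresponding values $\xi_i$ and $\delta_i$. Then $|\xi_i|/\delta_i\to\infty$.
\end{theorem}
\begin{proof}
Otherwise, a subsequence of the fields given by Lemma~\ref{pullback} converges to some $V\in\V$. This field satisfies \eqref{equi} for $f=f_{\lambda_0}$ throughout $\C$. Applying $\db$, we find that $\nu=\db V$ satisfies
\[
\nu=(\nu\circ f)\,\overline{f'}/f'\quad\text{almost everywhere}.
\]
By Theorem~\ref{main2} part (b), $I(f)$ has full area. So $\nu=0$, since otherwise $\nu/|\nu|$ would define an invariant line field on $I(f)$. Hence $V=0$, and \eqref{equi} gives $\sin z\equiv0$, which is absurd.
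\end{proof}

\section{Fast escaping parameters}

We are now able to transfer the good points from the dynamical plane to the parameter plane.

\begin{proof}[Proof of Theorem~\ref{main3}]
For large $k$, let $a=v_n(\lambda_0)$ be the first point of the critical orbit in $F_k$, and let $d=\min\{1,\dist(a,\partial F_k)\}$. Define
\[
s(\lambda)=h_\lambda(a+d)-h_\lambda(a),\qquad
\widehat h_\lambda(\zeta)=\frac{h_\lambda(a+d\zeta)-h_\lambda(a)}{s(\lambda)},\qquad
g_k(\lambda)=\frac{v_n(\lambda)-h_\lambda(a)}{s(\lambda)}.
\]
Then $g_k$ is holomorphic and $g_k(\lambda_0)=0$. Also, $\widehat h_\lambda$ is a holomorphic motion that fixes $0$ and $1$. By Schottky's theorem and Cauchy's estimate, there exist $C$ and $\rho_1\in(0,\rho)$, independent of $k$, such that
\begin{equation}\label{near}
|\partial_\lambda\widehat h_\lambda(\zeta)|\le C\ \text{ and }\ |\widehat h_\lambda(\zeta)-\zeta|\le1/8,\quad\text{for }|\zeta|\le1,\ |\lambda-\lambda_0|\le\rho_1.
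\end{equation}
Let $\Delta_k$ be the component of $\{\lambda\in D(\lambda_0,\rho_1):|g_k(\lambda)|<1/2\}$ that contains $\lambda_0$.

\smallskip
{\it Step 1. The derivative of $g_k$ is large.} Let $\lambda\in\Delta_k$. By \eqref{near}, $\widehat h_\lambda(\D)\supset D(0,7/8)$. So $D(v_n(\lambda),\delta)\subset F_k(\lambda)$, where $\delta=|s(\lambda)|/4$. By \eqref{nice2}, no point $v_j(\lambda)$ with $j<n$ lies on $\partial F_k(\lambda)$. Since $\Delta_k$ is connected, these points stay outside $F_k(\lambda)$, as they are at $\lambda_0$. Thus Lemma~\ref{pullback} applies.

If $\zeta\in\D$ is the point with $\widehat h_\lambda(\zeta)=g_k(\lambda)$, then differentiation gives
\[
\xi=s(\lambda)\big(g_k'(\lambda)-\partial_\lambda\widehat h_\lambda(\zeta)\big).
\]
So $|g_k'(\lambda)|\ge|\xi|/(4\delta)-C$. By Theorem~\ref{trans}, $g_k'(\lambda_0)\to\infty$ as $k\to\infty$, and there exists $\rho_2\in(0,\min\{\rho_1,1/2\})$ such that, for all large $k$,
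\begin{equation}\label{big}
|g_k'|\ge1\quad\text{on }\Delta_k\cap D(\lambda_0,\rho_2).
\end{equation}

\smallskip
{\it Step 2. The inverse of $g_k$ exists on $D(0,1/2)$.} Let $\psi_k$ be the branch of $g_k^{-1}$ with $\psi_k(0)=\lambda_0$. Let $r_k\le1/2$ be the largest radius such that $\psi_k$ extends to $D(0,r_k)$ with values in $\Delta_k\cap D(\lambda_0,\rho_2)$. There $\psi_k$ is univalent and, by \eqref{big}, $|\psi_k'|\le1$. If $r_k<1/2$, then the closure of the image must meet $\partial D(\lambda_0,\rho_2)$, since otherwise \eqref{big} would allow us to continue $\psi_k$ further. In particular, $r_k\ge\rho_2$.

Since $\psi_k'(0)\to0$, Koebe's theorem shows that $\psi_k-\lambda_0\to0$ uniformly on $D(0,r_k-\rho_2/2)$. As $|\psi_k'|\le1$, the whole image lies in $D(\lambda_0,3\rho_2/4)$ for large $k$. Hence $r_k=1/2$ for large $k$.

\smallskip
{\it Step 3. Good points give parameters in $\mathcal A$.} Take $k$ so large that $|\psi_k(u)-\lambda_0|<\rho_1/2$ for $|u|\le3/8$. For $|t|<2$ and $|\zeta|<1/4$, consider the equation
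\[
u=\widehat h_{\lambda_0+t(\psi_k(u)-\lambda_0)}(\zeta).
\]
By \eqref{near} and Rouch\'e's theorem, it has exactly one solution $u=p_t(\zeta)$ in $D(0,3/8)$, and $|p_t(\zeta)-\zeta|\le1/8$. The solution is holomorphic in $t$, and $p_0$ is the identity. Also $p_t$ is injective, because each $\widehat h_\lambda$ is injective. So $p_t$ is a holomorphic motion of $D(0,1/4)$ over $|t|<2$. By \cite{Sl}, $p_1$ extends to a $3$-quasiconformal map of the plane. Note that $p_1(D(0,1/4))\supset D(0,1/8)$.

By Lemma~\ref{dense} part (b), there is a set $Q\subset D(0,1/8)$ of area $\kappa$ such that $a+d\zeta\in E'$ for $\zeta\in Q$. Astala's theorem \cite{As} implies that a $K$-quasiconformal map $p$ of the plane satisfies
\[
\frac{\area p(Q)}{\area p(D)}\ge c_K\Big(\frac{\area Q}{\area D}\Big)^K,
\]
for every disc $D\supset Q$. Hence $\area p_1(Q)\ge\kappa'$, where $\kappa'>0$ is independent of $k$.

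If $\zeta\in Q$ and $\lambda=\psi_k(p_1(\zeta))$, then $g_k(\lambda)=\widehat h_\lambda(\zeta)$; that is, $v_n(\lambda)=h_\lambda(a+d\zeta)$. By Lemma~\ref{motion}, the orbit of $v_n(\lambda)$ under $f_\lambda$ stays within distance $1$ of the orbit of a good point of $f_{\lambda_0}$. So $\lambda\in\mathcal A$, by Lemma~\ref{fast}.

By Koebe's theorem, the set $\psi_k(p_1(Q))\subset\mathcal A$ lies in $D(\lambda_0,C|\psi_k'(0)|)$ and has area at least $c|\psi_k'(0)|^2$, where $c,C>0$ are independent of $k$. Since $\psi_k'(0)\to0$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
The set $\mathcal E$ is Borel and does not meet $\{|\lambda|<1\}$. By Theorem~\ref{main3}, no point of $\mathcal E$ with $|\lambda|>1$ is a density point of $\mathcal E$. The result follows from Lebesgue's density theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main4}]
Let $\mathcal B$ be the bifurcation locus. For $k\ge1$, consider the relatively open set
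\[
\mathcal B_k=\{\lambda\in\mathcal B:|\lambda|>1,\text{ and }|v_n(\lambda)|>k,\ |v_{n+1}(\lambda)|<1\text{ for some }n\ge k\}.
\]
By Montel's theorem, each neighbourhood of a point of $\mathcal B$ contains some $\lambda$ with $v_n(\lambda)\in\{k\pi,(k+1)\pi\}$, for some $n\ge k$. Then $v_j(\lambda)=0$ for $j>n$. Since the critical orbit is finite and $0$ is not superattracting, $0$ is repelling; that is, $|\lambda|>1$.

If the functions $v_j$ were normal near $\lambda$, then they would be uniformly small on a neighbourhood of $\lambda$, for $j>n$. As $0$ is repelling, this would force $v_{n+1}\equiv0$, whereas $v_{n+1}(\mu)\sim\mu^{n+2}$ as $\mu\to0$. So $\lambda\in\mathcal B_k$, and $\mathcal B_k$ is dense in $\mathcal B$.

The residual set $\bigcap_k\mathcal B_k$ consists of parameters whose critical orbits are unbounded and do not escape, so it lies in $\mathcal E\cap\{|\lambda|>1\}$. The second assertion follows by applying Theorem~\ref{main3} at the points of this dense set.
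\end{proof}

The oddness of $f_\lambda$ was used both to cut the plane with a single continuum through $0$ and to reduce to one critical orbit. This suggests the following questions.\\

{\bf Question 1} Does Theorem~\ref{main1} hold for each of the two critical orbits in the family $a\cos z+b$?\\

{\bf Question 2} Is the critical orbit of $f_\lambda$ bounded whenever $|\lambda|=1$? If so, then the proof of Theorem~\ref{main2} covers every $\lambda\neq0$.

\end{document}
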